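\documentclass[11pt, oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{teor}{Theorem}[section]
\newtheorem{lem}[teor]{Lemma}
\newtheorem{cor}[teor]{Corollary}
\newtheorem{prop}[teor]{Proposition}
\theoremstyle{definition}
\newtheorem{deft}[teor]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\uph}{\mathrm{H}}
\newcommand{\po}{\mathrm{PO}}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\bary}{bar}

\title[Mostow rigidity for proper cocycles]{Mostow rigidity for proper Zimmer cocycles of rank one lattices}
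\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Moraschini and Savini proved that a measurable cocycle $\Gamma\times X\to\po^\circ(n,1)$ of a hyperbolic lattice, with $n\geq3$, is cohomologous to the lattice embedding if its volume is maximal. We obtain the same conclusion for every \emph{proper} cocycle, that is, under the measurable analogue of being discrete and faithful. Nothing is assumed about volume, boundary maps or integrability, and the result holds for all lattices acting on rank one symmetric spaces of dimension at least three.

As a consequence, the isometry groups of these spaces are taut and their lattices are measure equivalence rigid. This removes the integrability hypothesis from the theorem of Bader, Furman and Sauer and answers a question of Zimmer. The main step constructs an integrable chain map from an arbitrary, possibly non-integrable, coupling.
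\end{abstract}

\maketitle

\section{Introduction}

\subsection{Historical background}

By the theorems of Mostow \cite{Mos} and Prasad \cite{Pra}, a lattice in a simple Lie group of rank one determines its own embedding, unless the group is locally isomorphic to $\mathrm{PSL}(2,\R)$. In higher rank, Zimmer \cite{Zim1} extended strong rigidity from homomorphisms to the cocycles that arise from orbit equivalences. In \cite[\S6]{Zim1} he asked whether this extension also holds in rank one, away from $\mathrm{PSL}(2,\R)$. Furman \cite{Fur} later used Zimmer's work to determine all groups measure equivalent to a higher rank lattice.

Bader, Furman and Sauer \cite{BFS1} formulated the problem in terms of tautness. A unimodular group $G$ is \emph{taut} if every $(G,G)$-coupling $\Omega$ admits an essentially unique measurable map $\Phi\colon\Omega\to G$ with $\Phi((a,b)\omega)=a\Phi(\omega)b^{-1}$. They proved that $\po(n,1)$, $n\geq3$, has this property for \emph{integrable} couplings, and left open whether integrability is needed. They also deduced the property for square-integrable couplings of the quaternionic and octonionic groups from a theorem of Fisher and Hitchman \cite{FH}. The case of integrable couplings of $\mathrm{PU}(n,1)$ was announced by Savini \cite{Sav2}. To our knowledge, no rank one group was known to be taut without an integrability condition.

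Building on \cite{BFS1} and on the volume of representations \cite{BBI}, Moraschini and Savini \cite{MS} attached a volume to each cocycle $\sigma\colon\Gamma\times X\to\po^\circ(n,1)$ with an essentially unique boundary map. Here $\Gamma<\po^\circ(n,1)$ is a torsion-free lattice and $n\geq3$. Their main theorem \cite[Theorem 1.1]{MS} states that
\[
|\Vol(\sigma)|\leq\Vol(\Gamma\backslash\mathbb H^n),
\]
with equality exactly when $\sigma$ is cohomologous to the lattice embedding through a map $X\to\po(n,1)$ of essentially constant sign. To apply it, one must know that the volume is maximal. For cocycles of couplings, this was available only in the integrable case \cite[Section 5.4]{MS}.

\subsection{Rigidity of proper cocycles}

Throughout, $\X$ and $\X'$ are rank one symmetric spaces of non-compact type, scaled so that their volume entropy is $1$. We set $G=\Isom(\X)$, $G'=\Isom(\X')$ and $n=\dim\X$. A cocycle $\sigma\colon\Gamma\times X\to G'$ is \emph{proper} if, for almost every $x$, the map $\gamma\mapsto\sigma(\gamma,x)$ is proper. For a representation of a torsion-free group, this means discrete and faithful.

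\begin{teor}\label{main}
Assume that $\dim\X\geq3$ and $\dim\X'\leq\dim\X$. Let $\Gamma<G$ be a lattice acting on a standard probability space $(X,\mu_X)$ and preserving the measure. A measurable cocycle $\sigma\colon\Gamma\times X\to G'$ is proper if and only if $\X'$ is isometric to $\X$ and there is a measurable map $f\colon X\to\Isom(\X,\X')$ such that
\[
\sigma(\gamma,x)=f(\gamma x)\,\gamma\,f(x)^{-1}
\]
for every $\gamma\in\Gamma$ and almost every $x\in X$.
\end{teor}

Neither dimensional hypothesis can be dropped, even for representations. Surface groups have Teichm\"uller deformations, and bending gives discrete faithful deformations of some lattices of $\po(n,1)$ inside $\po(n+1,1)$ \cite{JM}. In the real hyperbolic case we obtain the following strengthening of the theorem of Moraschini and Savini.

\begin{cor}\label{cor:max}
Let $\Gamma<\po^\circ(n,1)$ be a torsion-free lattice, $n\geq3$, and let $X$ be ergodic. For a cocycle $\sigma\colon\Gamma\times X\to\po^\circ(n,1)$ as in \cite[Theorem 1.1]{MS}, the following are equivalent:
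\begin{enumerate}
\item $|\Vol(\sigma)|=\Vol(\Gamma\backslash\mathbb H^n)$;
\item $\sigma$ is cohomologous in $\po(n,1)$ to the lattice embedding;
\item $\sigma$ is proper.
\end{enumerate}
In particular, the cocycle of every ergodic self-coupling of $\Gamma$ is maximal.
\end{cor}

We outline the proof of Theorem \ref{main}. After induction, a proper cocycle becomes a measurable embedding between two uniform lattices $\Gamma<G$ and $\Lambda<G'$. As in \cite{BFS1,BFS2}, we want to show that, in $\ell^1$-homology, the fundamental class of $\Gamma$ is a multiple of that of $\Lambda$. This is the step where those papers use integrability.

The embedding sends the edges of a triangulation of $\X$ to paths in $\X'$, whose lengths need not be integrable. By hyperbolicity of $\Lambda$, the resulting $1$-cochain can be chosen with bounded coboundary. Since $n\geq3$, the cochain is then the sum of an integrable cochain and a cocycle. The cocycle is again not integrable, but we show that it is a coboundary, because $\Gamma$ is non-amenable and its first $\ell^2$-Betti number vanishes (Proposition \ref{vanishing}). Removing it gives an integrable chain map (Proposition \ref{chainmap}). This is the new part of the argument.

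The chain map forces the volume of the embedding to be maximal. To treat all rank one spaces together, we measure volume with the barycentre method of Besson, Courtois and Gallot \cite{BCG}. We use the barycentric simplices of Lafont and Schmidt \cite{LS}, and natural maps of the kind introduced for foliations by Boland and Connell \cite{BC} and for cocycles by Savini \cite{Sav1}.

\subsection{Tautness and measure equivalence}

The same argument answers Zimmer's question in every rank one case.

\begin{teor}\label{taut}
Assume that $\dim\X\geq3$. If $\Omega$ is a $(G,G')$-coupling, then $\X'$ is isometric to $\X$, and there is an essentially unique measurable map $N\colon\Omega\to\Isom(\X,\X')$ with $N_{(a,b)\omega}=bN_\omega a^{-1}$ for $(a,b)\in G\times G'$. In particular, $G$ is taut.
\end{teor}

For instance, lattices in $\po(3,1)$ and $\po(5,1)$ are not measure equivalent, although all their $\ell^2$-Betti numbers vanish. We record two further consequences.

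\begin{cor}\label{cor:ME}
Assume that $\dim\X\geq3$.
\begin{enumerate}
\item A countable group is measure equivalent to a lattice in $G$ if and only if its quotient by some finite normal subgroup is isomorphic to a lattice in $G$.
\item If $(\Omega,m)$ is a coupling of two lattices $\Gamma_1,\Gamma_2<G$, then
\[
\frac{m(\Gamma_1\backslash\Omega)}{m(\Gamma_2\backslash\Omega)}=\frac{\covol(\Gamma_1)}{\covol(\Gamma_2)}.
\]
In particular, two lattices in $G$ with orbit equivalent free probability measure-preserving actions have the same covolume.
\end{enumerate}
\end{cor}

\subsection*{Plan of the paper}
Section \ref{sec:cocycles} relates proper cocycles to measurable embeddings, and Section \ref{sec:l1} collects the facts on $\ell^1$-homology that we need. Section \ref{sec:vanishing} contains the vanishing result. In Section \ref{sec:degree} we use it to build the chain map and to prove a proportionality formula. Section \ref{sec:volume} deals with natural maps and a Milnor--Wood type inequality. The results stated above are proved in Section \ref{sec:rigidity}.

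\section{Proper cocycles and measurable embeddings}\label{sec:cocycles}

All measure spaces are standard and $\sigma$-finite, and identities between measurable maps hold almost everywhere. A \emph{fundamental domain} for an action of a countable group is a measurable set whose translates partition the space up to a null set.

Let a countable group $\Gamma$ act on a probability space $(X,\mu_X)$, preserving the measure, and let $H$ be a locally compact second countable group with left Haar measure $m_H$. A \emph{cocycle} is a measurable map $\sigma\colon\Gamma\times X\to H$ with $\sigma(\gamma\gamma',x)=\sigma(\gamma,\gamma'x)\sigma(\gamma',x)$. It defines the measure-preserving \emph{skew action} $\gamma(x,h)=(\gamma x,\sigma(\gamma,x)h)$ on $X\times H$.

\begin{lem}\label{proper}
If the skew action has a fundamental domain, then $\sigma$ is proper. The converse holds if $\Gamma$ acts freely on $X$.
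\end{lem}

\begin{proof}
Let $B_1\subset B_2\subset\cdots$ be compact sets whose interiors cover $H$. The invariant function $\sum_\gamma 1_{X\times B_j}\circ\gamma$ has integral $m_H(B_j)<\infty$ over a fundamental domain, so it is finite almost everywhere. Thus, for almost every $(x,h)$, all the sets $\{\gamma:\sigma(\gamma,x)h\in B_j\}$ are finite, and $\sigma$ is proper.

Conversely, if $\sigma$ is proper, almost every orbit meets each $X\times B_j$ in a finite set. Take the first $j$ for which this set is non-empty, and select its least point for a fixed Borel linear order. If the action is free, the selected points form a fundamental domain.
\end{proof}

\begin{deft}
Let $\Gamma,\Lambda$ be countable groups. A \emph{measurable embedding} of $\Gamma$ into $\Lambda$ is a non-zero measure space $(\Omega,m)$ with a measure-preserving action of $\Gamma\times\Lambda$, such that $\Lambda$ has a fundamental domain $X$ of finite measure and $\Gamma$ has a fundamental domain $Y$. It is a \emph{coupling} if also $m(Y)<\infty$.
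\end{deft}

We follow the terminology of \cite{Gur}, where self-embeddings of mapping class groups are studied. Similarly, a $(G,G')$-coupling is a measure-preserving $(G\times G')$-space which is isomorphic to $G\times Y$ as a $G$-space and to $G'\times X$ as a $G'$-space, with $X,Y$ of finite positive measure \cite{BFS1}.

Let $\Omega$ be a measurable embedding. We identify $X$ with the finite measure $\Gamma$-space $\Lambda\backslash\Omega$. Let $S$ be a countable free $\Gamma$-set and $T$ a countable free $\Lambda$-set, with sets of orbit representatives $\overline S$ and $\overline T$. Both $X\times\overline S\times T$ and $Y\times S\times\overline T$ are fundamental domains for $\Gamma\times\Lambda$ in $\Omega\times S\times T$. This gives the \emph{mass transport identity}
\begin{equation}\label{mtp}
\int_X\sum_{s\in\overline S}\sum_{t\in T}a_\omega(s,t)\,dm=\int_Y\sum_{t\in\overline T}\sum_{s\in S}a_\omega(s,t)\,dm
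\end{equation}
for every invariant function $a$ that is non-negative or absolutely integrable on one of these domains.

\section{Uniform lattices and $\ell^1$-homology}\label{sec:l1}

We fix torsion-free uniform lattices $\Gamma$ and $\Lambda$ in the identity components of $G$ and $G'$. They exist by theorems of Borel and Selberg. We orient $\X$ and $\X'$, and put $M=\Gamma\backslash\X$ and $M'=\Lambda\backslash\X'$. Choose smooth triangulations of $M$ and $M'$ with ordered vertices, and lift them to triangulations $K$ of $\X$ and $L$ of $\X'$.

We write $K_k,L_k$ for the sets of $k$-simplices, and $\overline K_k,\overline L_k$ for finite sets of orbit representatives. For a top-dimensional simplex $s$, the sign $\varepsilon(s)=\pm1$ compares the order of its vertices with the orientation. We fix vertices $o\in K_0$ and $o'\in L_0$. Chains have real coefficients. For a $\Gamma$-module $V$, the complex $C^j(V)=\mathrm{Hom}_\Gamma(C_j(K),V)$ with $\delta a=a\circ\partial$ computes $\uph^j(\Gamma;V)$.

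We use three known results.

\begin{itemize}
\item[(F1)] (Mineyev \cite{Min1}.) For each $k\geq1$ there is $C$ such that every finite $k$-cycle $z$ in $K$ bounds a finite chain of $\ell^1$-norm at most $C\|z\|_1$. The same holds in $L$.
\item[(F2)] (Mineyev \cite[Theorem 10]{Min2}.) There is a $\Lambda$-equivariant map $q\colon\Lambda o'\times\Lambda o'\to C_1(L)$ with $\partial q(a,b)=b-a$ and
\[
\sup_{a,b,c}\|q(b,c)-q(a,c)+q(a,b)\|_1<\infty.
\]
It is the image of Mineyev's bicombing under an equivariant cellular map from a Cayley graph of $\Lambda$ to $L$.
\item[(F3)] (Borel \cite{Bor}.) The $\ell^2$-Betti numbers of $\Gamma$ vanish outside degree $n/2$. In particular $b_1^{(2)}(\Gamma)=0$ if $n\geq3$.
\end{itemize}

The following lemma is a standard consequence of (F1); compare \cite{AG}.

\begin{lem}\label{exact}
For every measure space $Z$, the complexes $L^1(Z;\ell^1(K_*))$ and $L^1(Z;\ell^1(L_*))$ are exact in positive degrees.
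\end{lem}

\begin{proof}
We first show that an $\ell^1$-cycle $z$ of degree $k\geq1$ is a limit of finite cycles. If $k\geq2$, truncate $z$. The boundary of the truncation is a finite cycle of small norm, and we subtract a small filling of it given by (F1).

If $k=1$, orient the edges so that $z\geq0$. Enumerate the directed simple loops, and subtract in turn the largest multiple of each one that keeps the chain non-negative. The remainders converge in $\ell^1$ to a cycle $z'\geq0$ whose support contains no directed loop. Suppose that an edge from $u$ to $v$ lies in this support, and let $U$ be the set of vertices reachable from $v$ along it. No edge of the support leaves $U$, and one enters it. Hence $\sum_{w\in U}\partial z'(w)>0$, which is absurd. So $z'=0$.

Therefore $z$ is an absolutely convergent sum of finite cycles, and (F1) gives an $\ell^1$-filling. This proves the lemma when $Z$ is a point. The general case follows because, by the open mapping theorem, $L^1(Z;\cdot)$ preserves surjections of Banach spaces.
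\end{proof}

\begin{lem}\label{duality}
Let $W$ be a measure-preserving $\Gamma$-space with a fundamental domain. Then $\uph^j(\Gamma;L^1(W))=0$ for $j\leq n-1$.
\end{lem}

\begin{proof}
By Poincar\'e duality, this group is $\uph_{n-j}(\Gamma;L^1(W))$. If $Z$ is a fundamental domain, then $C_*(K)\otimes_\Gamma L^1(W)\cong L^1(Z;\ell^1(K_*))$, and Lemma \ref{exact} applies.
\end{proof}

\section{A vanishing result}\label{sec:vanishing}

In this section $\Gamma$ may be any finitely presented non-amenable group. Let $\Sigma$ be a finite generating set, and let $\Gamma$ act on a finite measure space $(X,\mu_X)$, preserving the measure. Let $\pi\colon W\to X$ be an equivariant Borel map with countable fibres. We give $W$ the invariant measure obtained by integrating the counting measures of the fibres, and we assume that \emph{$\Gamma$ has a fundamental domain in $W$}.

For a measurable function $v$ on $W$ and $p\in\{1,2\}$, put
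\[
|v|_p(x)=\Big(\sum_{w\in\pi^{-1}(x)}|v(w)|^p\Big)^{1/p},\qquad \cL^p(W)=\{v:\ |v|_p<\infty\text{ a.e.}\}.
\]
These are $\Gamma$-modules with $L^1(W)\subset\cL^1(W)\subset\cL^2(W)$. No integrability over $X$ is required of their elements. Each $\cL^p(W)$ is complete for the topology in which $v_j\to0$ means that $|v_j|_p\to0$ in measure.

\begin{lem}\label{gap}
There is a constant $C$ such that, for $p\in\{1,2\}$, $v\in\cL^p(W)$ and $t>0$,
\[
\mu_X\{|v|_p\geq t\}\leq C\sum_{\gamma\in\Sigma}\int_X\min\{1,\,t^{-1}|\gamma v-v|_p\}\,d\mu_X .
\]
\end{lem}

\begin{proof}
By scaling, assume $t=1$. Put $\bar v=v/\max\{1,|v|_p\circ\pi\}$, and define $u\in L^1(W)$ by $u(w)=|\bar v(w)|^p$. Then $\|u\|_1\geq\mu_X\{|v|_p\geq1\}$. Radial retraction onto the unit ball of a normed space is $2$-Lipschitz. Using also the Cauchy--Schwarz inequality when $p=2$, we get
\[
|\gamma u-u|_1\leq2|\gamma\bar v-\bar v|_p\leq4\min\{1,|\gamma v-v|_p\}.
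\]
By non-amenability, there is $C_0$ with $\|a\|_1\leq C_0\sum_{\gamma\in\Sigma}\|\gamma a-a\|_1$ for all $a\in\ell^1(\Gamma)$. Integrating over a fundamental domain gives the same inequality in $L^1(W)$. We apply it to $u$ and take $C=4C_0$.
\end{proof}

The first step of the next proof is a dimension argument in the spirit of Gaboriau \cite{Gab}. For the corresponding statement with coefficients in $\ell^2(\Gamma)$, see \cite{PT}.

\begin{prop}\label{vanishing}
If $b_1^{(2)}(\Gamma)=0$, then $\uph^0(\Gamma;\cL^1(W))=\uph^1(\Gamma;\cL^1(W))=0$.
\end{prop}

\begin{proof}
Degree zero is immediate from Lemma \ref{gap}. Let $R$ be a finite set of defining relators. For any module $V$, the group $\uph^1(\Gamma;V)$ is the middle cohomology of
\[
V\xrightarrow{\ \delta^0\ }V^\Sigma\xrightarrow{\ \delta^1\ }V^R .
\]
Here $\delta^0h=(\gamma h-h)_{\gamma\in\Sigma}$, and $\delta^1$ is a matrix over $\mathbb Z\Gamma$ whose entries are supported in a finite set $F\subset\Gamma$. Fix $c\in\cL^1(W)^\Sigma$ with $\delta^1c=0$.

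\smallskip
\emph{Step 1: $c$ is a limit of coboundaries in $\cL^2(W)$.}
In this step we use complex scalars, and take real parts at the end. The crossed product $\mathcal M=L^\infty(X)\rtimes\Gamma$ has a faithful normal finite trace. We denote its extension to $\Sigma\times\Sigma$ matrices by $\tau$.

The actions of $L^\infty(X)$ and $\Gamma$ on $L^2(W)$ extend to a normal representation of $\mathcal M$. Indeed, let $Z\subset W$ be a fundamental domain. Then $L^2(W)=\int_Z^\oplus\ell^2(\Gamma)$ is the pullback of the standard representation $\int_X^\oplus\ell^2(\Gamma)$ along the non-singular map $\pi|_Z$.

The sets
\[
X_k=\{x:\ |c_\gamma|_2(x)\leq k\text{ for all }\gamma\in\Sigma\},\qquad X_k'=\bigcap_{\gamma\in F}\gamma X_k
\]
increase to $X$. Let $P_k,P_k'$ be the operators of multiplication by their indicator functions. Then $P_kc\in L^2(W)^\Sigma$ and $P_k'\delta^1P_kc=P_k'\delta^1c=0$.

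Let $E_k\in M_\Sigma(\mathcal M)$ be the kernel projection of $P_k'\delta^1$, so that $E_kP_kc=P_kc$. The projections $E_k$ decrease to the kernel projection $E$ of $\delta^1$. Since $b_1^{(2)}(\Gamma)=0$, this is also the range projection of $\delta^0$.

Fix $j$, and let $Q_k$ and $Q$ be the range projections of $P_jE_k$ and $P_jE$. The $Q_k$ decrease and dominate $Q$. From $P_jE_k=P_jE+P_j(E_k-E)$ we obtain
\[
\tau(Q_k)\leq\tau(Q)+\tau(E_k-E)\longrightarrow\tau(Q).
\]
Hence $\inf_kQ_k=Q$. For $k\geq j$, the vector $P_jc=P_jE_kP_kc$ lies in the range of $Q_k$. It therefore lies in the range of $Q$, which is the closure of $P_j\delta^0L^2(W)$. Choose $h_j\in L^2(W)$ with $\|P_j(\delta^0h_j-c)\|_2\leq1/j$. Then $\delta^0h_j\to c$ in $\cL^2(W)^\Sigma$.

\smallskip
\emph{Step 2: $c$ is a coboundary in $\cL^2(W)$.}
Lemma \ref{gap}, applied with $p=2$ to $h_j-h_k$, shows that $(h_j)$ is Cauchy in $\cL^2(W)$. Its limit $h$ satisfies $\delta^0h=c$.

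\smallskip
\emph{Step 3: $h$ belongs to $\cL^1(W)$.}
For $\eta>0$, put $v_\eta(w)=\max\{|h(w)|-\eta,0\}$. This function has finite support in almost every fibre, so it lies in $\cL^1(W)$. Moreover $|\gamma v_\eta-v_\eta|\leq|c_\gamma|$ pointwise, and $|v_\eta|_1$ increases to $|h|_1$ as $\eta\to0$. Lemma \ref{gap} with $p=1$ gives
\[
\mu_X\{|h|_1>t\}\leq C\sum_{\gamma\in\Sigma}\int_X\min\{1,\,t^{-1}|c_\gamma|_1\}\,d\mu_X.
\]
The right-hand side tends to $0$ as $t\to\infty$. Thus $|h|_1$ is finite almost everywhere.
\end{proof}

\section{The degree of a measurable embedding}\label{sec:degree}

We return to the lattices of Section \ref{sec:l1} and assume $n\geq3$. Let $\Omega$ be a measurable embedding of $\Gamma$ into $\Lambda$. We let $\Gamma$ act trivially on $L$, and $\Lambda$ trivially on $K$.

There are measurable families of maps $u_\omega\colon K_0\to\Lambda o'$ and $\bar u_\omega\colon L_0\to\Gamma o$ with
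\begin{equation}\label{vertex}
u_{(\gamma,\lambda)\omega}(\gamma v)=\lambda u_\omega(v),\qquad \bar u_{(\gamma,\lambda)\omega}(\lambda v')=\gamma\bar u_\omega(v').
\end{equation}
To obtain them, let them be constant on the fundamental domains $X\times\overline K_0$ and $Y\times\overline L_0$, and extend equivariantly.

\subsection{An integrable chain map}

Put $W_k=\Lambda\backslash(\Omega\times L_k)$. It fibres over $X=\Lambda\backslash\Omega$ with fibre $L_k$. As a $\Gamma$-space it is a finite union of copies of $\Omega$, so it has a fundamental domain. Hence Lemma \ref{duality} and, by (F3), Proposition \ref{vanishing} apply to it.

An element of $\cL^1(W_k)$ is a $\Lambda$-equivariant map $\Omega\to\ell^1(L_k)$, and $L^1(W_k)\cong L^1(X;\ell^1(L_k))$. The boundary operator of $L$ makes $\cL^1(W_*)$ and $L^1(W_*)$ into complexes of $\Gamma$-modules. The \emph{augmentation} of an element of $\cL^1(W_0)$ is the sum of its coefficients, which is a function on $X$.

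\begin{prop}\label{chainmap}
There is a $\Gamma$-equivariant chain map $A\colon C_*(K)\to L^1(W_*)$ such that $A_0(v)$ has augmentation $1$ for every vertex $v$.
\end{prop}

\begin{proof}
Define $F_0\in C^0(\cL^1(W_0))$ and $F_1\in C^1(\cL^1(W_1))$ by
\[
F_0(v)(\omega)=u_\omega(v),\qquad F_1(v_0,v_1)(\omega)=q\big(u_\omega(v_0),u_\omega(v_1)\big).
\]
Then $\partial F_1=\delta F_0$. By (F2), the chains $\delta F_1(s)(\omega)$ have uniformly bounded norm. Since $m(X)<\infty$, it follows that $\delta F_1$ is a cocycle in $C^2(L^1(W_1))$.

As $n\geq3$, Lemma \ref{duality} gives $A_1\in C^1(L^1(W_1))$ with $\delta A_1=\delta F_1$. Thus $F_1-A_1$ is a $1$-cocycle with values in $\cL^1(W_1)$. By Proposition \ref{vanishing}, there is $h\in C^0(\cL^1(W_1))$ with $F_1-A_1=\delta h$. Set
\[
A_0=F_0-\partial h .
\]
Then $\delta A_0=\partial A_1$. The boundary of an $\ell^1$-chain has augmentation $0$, so each $A_0(v)$ has augmentation $1$.

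We check that $A_0$ is integrable. The cocycle $\delta A_0=\partial A_1$ takes values in $L^1(W_0)$. By Lemma \ref{duality}, it equals $\delta A_0'$ for some $A_0'\in C^0(L^1(W_0))$. The difference $A_0-A_0'$ belongs to $\uph^0(\Gamma;\cL^1(W_0))=0$, so $A_0=A_0'$.

Finally, suppose that $k\geq2$ and that $A$ is defined in degrees less than $k$. For $s\in\overline K_k$, the chain $A_{k-1}(\partial s)$ is a cycle of positive degree in $L^1(W_*)$. By Lemma \ref{exact} it has a filling $A_k(s)$, and we extend equivariantly.
\end{proof}

\subsection{The proportionality formula}

Let $S=K_0\sqcup L_0$, with its action of $\Gamma\times\Lambda$. We identify simplices of $K$ and $L$ with their ordered tuples of vertices.

\begin{deft}
A \emph{bounded $n$-cocycle over $\Omega$} is a bounded measurable function $\Theta\colon\Omega\times S^{n+1}\to\R$ which is invariant under $\Gamma\times\Lambda$, and such that each $\Theta_\omega$ is annihilated by the homogeneous coboundary operator. We put
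\[
\Theta_\omega[M]=\sum_{s\in\overline K_n}\varepsilon(s)\Theta_\omega(s),
\]
and define $\Theta_\omega[M']$ in the same way when $\dim\X'=n$.
\end{deft}

\begin{prop}\label{proportionality}
If $\dim\X'<n$, then $\int_X\Theta_\omega[M]\,dm=0$ for every bounded $n$-cocycle $\Theta$ over $\Omega$. If $\dim\X'=n$, there is a $(\Gamma\times\Lambda)$-invariant function $\deg\colon\Omega\to\R$, integrable on $Y$, such that for every such $\Theta$
\begin{equation}\label{formula}
\int_X\Theta_\omega[M]\,dm=\int_Y\deg(\omega)\,\Theta_\omega[M']\,dm .
\end{equation}
\end{prop}

\begin{proof}
Let $\mathcal B_k$ be the $\Gamma$-module of $\Lambda$-equivariant measurable maps $b\colon\Omega\to\ell^1(S^{k+1})$ with $\int_X\|b\|_1\,dm<\infty$. With the homogeneous boundary operator, the augmented complex $\mathcal B_*\to L^1(X)$ is exact. A contraction is given by coning with the vertex $o$, which is fixed by $\Lambda$.

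There are two equivariant chain maps $C_*(K)\to\mathcal B_*$. One sends a simplex to the constant map whose value is that simplex. The other is the map $A$ of Proposition \ref{chainmap}, followed by the inclusion $L^1(W_*)\subset\mathcal B_*$. Both send vertices to elements of augmentation $1$. Since $C_*(K)$ is free, they are equivariantly chain homotopic.

The functional $b\mapsto\int_X\langle\Theta_\omega,b(\omega)\rangle\,dm$ on $\mathcal B_n$ is $\Gamma$-invariant and vanishes on boundaries. The boundary of $z=\sum_{s\in\overline K_n}\varepsilon(s)s$ vanishes in the $\Gamma$-coinvariants. So the functional takes the same value on the two images of $z$. Writing $A_\omega(s,t)$ for the coefficient of $t$ in $A(s)(\omega)$, we get
\begin{equation}\label{compare}
\int_X\Theta_\omega[M]\,dm=\int_X\sum_{s\in\overline K_n}\sum_{t\in L_n}\varepsilon(s)A_\omega(s,t)\Theta_\omega(t)\,dm .
\end{equation}
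If $\dim\X'<n$, then $L_n$ is empty and we are done.

Assume $\dim\X'=n$. By \eqref{mtp}, the sum $\sum_{s\in K_k}|A_\omega(s,t)|$ is integrable on $Y$ for every $k$ and every $t\in L_k$. In particular, it is finite almost everywhere. We may therefore define a locally finite $n$-chain in $L$ by
\[
D_\omega(t)=\sum_{s\in K_n}\varepsilon(s)A_\omega(s,t).
\]
For $t'\in L_{n-1}$ we have $\partial D_\omega(t')=\sum_{s\in K_n}\varepsilon(s)A_\omega(\partial s,t')$. This sum converges absolutely after expanding $\partial s$, and each $(n-1)$-simplex of $K$ occurs in it twice, with opposite signs. So $D_\omega$ is a cycle.

As $\X'$ is a connected oriented $n$-manifold, $D_\omega(t)=\deg(\omega)\varepsilon(t)$ for some real number $\deg(\omega)$. The function $\deg$ is invariant and integrable on $Y$. Applying \eqref{mtp} to the right-hand side of \eqref{compare} gives \eqref{formula}.
\end{proof}

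\section{The volume of a measurable embedding}\label{sec:volume}

In this section $\dim\X=\dim\X'=n\geq3$. Constructions described for one of the two spaces are also used for the other.

\subsection{Barycentres}

We recall the barycentre method of \cite{BCG}. Let $B_\xi$ be the Busemann function of a boundary point $\xi$, normalized to vanish at the base point. Let $\nu_p$ be the visual probability measure at $p$. Since the entropy is $1$, the Hessian of $B_\xi$ has trace $1$ and $d\nu_p/d\nu_o(\xi)=e^{-B_\xi(p)}$.

Let $\cP(\X')$ be the set of non-atomic probability measures on $\partial\X'$. For $\mu\in\cP(\X')$, the function $y\mapsto\int B_\eta(y)\,d\mu(\eta)$ is proper and has positive definite Hessian. Its unique minimum point $\bary(\mu)$ depends continuously and equivariantly on $\mu$, and $\bary(\nu_y)=y$. At $\bary(\mu)$, consider the forms
\[
\mathsf H=\int dB_\eta\otimes dB_\eta\,d\mu(\eta),\qquad \mathsf K=\int\nabla dB_\eta\,d\mu(\eta),
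\]
both of trace $1$. There is a constant $c>0$, depending only on $\X'$, such that
\begin{equation}\label{BCG}
\frac{\sqrt{\det\mathsf H}}{\det\mathsf K}\leq n^{n/2}\Big(1-c\,\big\|\mathsf H-\tfrac1nI\big\|^2\Big),
\end{equation}
where the norm is the Hilbert--Schmidt norm. This is \cite[Appendice B]{BCG}; the case of the Cayley plane was completed by Ruan \cite{Rua}. Ruan states the inequality for measures in the Lebesgue class, and it extends to $\cP(\X')$ by weak-$*$ continuity.

We use their Jacobian estimate in the following form.

\begin{lem}\label{jacobian}
Let $U$ be a Riemannian manifold, possibly with corners, and let $(Z,\zeta)$ be a measure space. Let $z\mapsto\theta_z\in\Prob(\partial\X')$ be measurable, and let $\psi\colon U\to L^2(Z)$ be a smooth map into the unit sphere. Suppose that the measures $\mu_p=\int\psi_p(z)^2\theta_z\,d\zeta(z)$ are non-atomic. Then $N(p)=\bary(\mu_p)$ is smooth. If $\dim U=n$ and $\mathsf Q(v,v)=4\|d\psi(v)\|^2$, then
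\[
|\Jac N|\leq n^{n/2}\sqrt{\det\mathsf Q}.
\]
At a point where $\mathsf Q=\frac1nI$ and $|\Jac N|=1$, the differential of $N$ is an isometry.
\end{lem}

\begin{proof}
The point $N(p)$ is defined by $\int dB_\eta|_{N(p)}\,d\mu_p(\eta)=0$, so $N$ is smooth by the implicit function theorem. Differentiating this equation gives
\[
\mathsf K(dN(v),w)=-2\iint\psi_p(z)\,d\psi(v)(z)\,dB_\eta(w)\,d\theta_z(\eta)\,d\zeta(z).
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
|\mathsf K(dN(v),w)|\leq\mathsf Q(v,v)^{1/2}\,\mathsf H(w,w)^{1/2}.
\end{equation}
Hence $\det\mathsf K\cdot|\Jac N|\leq\sqrt{\det\mathsf Q\,\det\mathsf H}$, and \eqref{BCG} gives the bound.

In the last situation, \eqref{BCG} forces $\mathsf H=\frac1nI$ and $\det\mathsf K=n^{-n}$. Since $\mathsf K$ is positive of trace $1$, it equals $\frac1nI$. Then \eqref{CS} shows that $\|dN\|\leq1$, and a linear contraction with Jacobian $\pm1$ is an isometry.
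\end{proof}

For $\mu_0,\dots,\mu_n\in\cP(\X')$, let $V_{\X'}(\mu_0,\dots,\mu_n)$ be the integral of the volume form over the smooth singular simplex
\[
\Delta^n\to\X',\qquad t\mapsto\bary\Big(\sum t_i\mu_i\Big).
\]
The function $V_{\X'}$ is continuous and invariant under orientation-preserving isometries. It is a cocycle by Stokes' theorem. It is also bounded, as in \cite{LS}: write $t_i=a_i^2$ with $a$ in the positive part of the unit sphere of $\R^{n+1}$, and apply Lemma \ref{jacobian} to $\psi_a=a$.

\subsection{Natural maps}

Let $\Omega$ be a measurable embedding of $\Gamma$ into $\Lambda$.

\begin{deft}
A \emph{boundary field} is a measurable map $\phi\colon\Omega\times\partial\X\to\Prob(\partial\X')$ such that $\phi_{(\gamma,\lambda)\omega}(\gamma\xi)=\lambda\phi_\omega(\xi)$. For $p\in\X$ we set
\[
\mu_{\omega,p}=\int_{\partial\X}\phi_\omega(\xi)\,d\nu_p(\xi).
\]
\end{deft}

Boundary fields exist by the following result of Zimmer \cite[Section 4.3]{Zim2}. If a closed subgroup $H<G$ acts on $X$, preserving a finite measure, then its action on $X\times\partial\X$ is amenable. So every cocycle $\sigma\colon H\times X\to G'$ admits a measurable map
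\begin{equation}\label{amenable}
\phi^\sigma\colon X\times\partial\X\to\Prob(\partial\X'),\qquad \phi^\sigma(hx,h\xi)=\sigma(h,x)\phi^\sigma(x,\xi).
\end{equation}
For the cocycle $\Gamma\times X\to\Lambda$ of $\Omega\cong X\times\Lambda$, extending $\phi^\sigma$ equivariantly gives a boundary field.

\begin{lem}\label{atoms}
For almost every $\omega$, all the measures $\mu_{\omega,p}$ are non-atomic.
\end{lem}

\begin{proof}
We first show that the atomic part of $\mu_{\omega,p}$ does not depend on $p$. Let $\mathcal A$ be the operator of averaging over unit balls in $\X$. The average of the visual measures over the unit ball about $p$ is invariant under the stabilizer of $p$, so it equals $\nu_p$. Hence the continuous functions $a_{\omega,\eta}(p)=\mu_{\omega,p}(\{\eta\})$ are fixed by $\mathcal A$. For a given $\omega$, only countably many of them are non-zero.

Put $e_\omega=\sum_\eta a_{\omega,\eta}^2\leq1$. Then $(\mathcal Ae_\omega-e_\omega)(p)$ is the sum of the variances of the functions $a_{\omega,\eta}$ on the unit ball about $p$. The function $\int_Xe_\omega\,dm$ descends to $M$, and $\mathcal A$ preserves integrals over $M$. So these variances vanish for almost every $(\omega,p)$. It follows that, for almost every $\omega$, all the $a_{\omega,\eta}$ are constant. Denote the common atomic part by $\alpha_\omega$. It satisfies $\alpha_{(\gamma,\lambda)\omega}=\lambda\alpha_\omega$.

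Let $\beta\colon\X'\to\ell^1(L_0)$ be the map of barycentric coordinates of the triangulation. It is $\Lambda$-equivariant and uniformly continuous. Let $\rho_j(y,\eta)$ be the average of $\beta$ along the initial segment of length $j$ of the ray from $y$ to $\eta$. After a shift of parameter, the distance between two rays with the same endpoint tends to zero. Thus $\|\rho_j(y,\eta)-\rho_j(y',\eta)\|_1\to0$ for all $y,y',\eta$. Define $v_j\in\cL^1(W_0)$ by
\[
v_j(\omega)=\int\rho_j(u_\omega(o),\eta)\,d\alpha_\omega(\eta).
\]
Then $|v_j|_1$ is the total mass of $\alpha_\omega$, for every $j$. By \eqref{vertex}, $\gamma v_j$ is given by the same formula with $u_\omega(\gamma o)$ in place of $u_\omega(o)$. Hence $|\gamma v_j-v_j|_1\to0$ pointwise, and Lemma \ref{gap} gives $\alpha_\omega=0$ almost everywhere.
\end{proof}

The \emph{natural map} of $\phi$ is the family
\[
N_\omega\colon\X\to\X',\qquad N_\omega(p)=\bary(\mu_{\omega,p}).
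\]
It satisfies $N_{(\gamma,\lambda)\omega}=\lambda N_\omega\gamma^{-1}$. Apply Lemma \ref{jacobian} with $Z=(\partial\X,\nu_o)$, $\theta=\phi_\omega$ and $\psi_p(\xi)=e^{-B_\xi(p)/2}$. Here
\[
\mathsf Q(v,v)=\int dB_\xi(v)^2\,d\nu_p(\xi)=\tfrac1n|v|^2 .
\]
So $N_\omega$ is smooth and $|\Jac N_\omega|\leq1$. Where equality holds, its differential is an isometry.

\subsection{A Milnor--Wood type inequality}

For $s=(s_0,\dots,s_n)\in K_n$, put $V_\omega(s)=V_{\X'}(\mu_{\omega,s_0},\dots,\mu_{\omega,s_n})$, and define
\[
\Vol(\Omega,\phi)=\int_X\sum_{s\in\overline K_n}\varepsilon(s)V_\omega(s)\,dm .
\]

\begin{prop}\label{MW}
Let $\mathcal F\subset\X$ be the union of the simplices in $\overline K_n$. Then
\begin{equation}\label{natvol}
\Vol(\Omega,\phi)=\int_X\int_{\mathcal F}N_\omega^*\vol_{\X'}\,dm .
\end{equation}
Consequently $\Vol(\Omega,\phi)\leq m(X)\Vol(M)$. If equality holds, then $N_\omega$ is an isometry for almost every $\omega$.
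\end{prop}

\begin{proof}
View each $s\in K_k$ as a smooth map $\Delta^k\to\X$, compatibly with faces and with the action of $\Gamma$. Define $T_{\omega,s}\colon\Delta^k\times[0,1]\to\X'$ by
\[
T_{\omega,s}(t,r)=\bary\Big((1-r)\mu_{\omega,s(t)}+r\sum_it_i\mu_{\omega,s_i}\Big).
\]
The measure in brackets is $\int\rho(t,r,\xi)\phi_\omega(\xi)\,d\nu_o(\xi)$, where $\rho$ is a smooth positive function independent of $\omega$. Apply Lemma \ref{jacobian} with $\psi=\sqrt\rho$. It shows that $T_{\omega,s}$ is smooth. For $s\in K_{n-1}$, it also shows that $b_\omega(s)=\int T_{\omega,s}^*\vol_{\X'}$ is bounded independently of $\omega$.

Since $b_{(\gamma,\lambda)\omega}(\gamma s)=b_\omega(s)$, the integral $\int_Xb_\omega\,dm$ is a $\Gamma$-invariant cochain on $K$. By Stokes' theorem, for $s\in K_n$,
\[
V_\omega(s)-\int_sN_\omega^*\vol_{\X'}=\pm b_\omega(\partial s),
\]
with a sign depending only on $n$. Integrate over $X$ and evaluate on the fundamental cycle of $M$. The right-hand side disappears, and we get \eqref{natvol}.

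The inequality follows from $|\Jac N_\omega|\leq1$. If equality holds, then $\Jac N_\omega=1$ almost everywhere on $X\times\mathcal F$. By equivariance and continuity, for almost every $\omega$ this holds on all of $\X$. So $N_\omega$ is a local isometry between complete simply connected manifolds, hence an isometry.
\end{proof}

Consider the special case $\Omega=\Gamma=\Lambda$, with $(\gamma,\lambda)\omega=\lambda\omega\gamma^{-1}$ and $\phi_\omega(\xi)=\delta_{\omega\xi}$. Then \eqref{natvol} reads
\begin{equation}\label{visual}
\sum_{s\in\overline K_n}\varepsilon(s)V_\X(\nu_{s_0},\dots,\nu_{s_n})=\Vol(M).
\end{equation}
This identity concerns $\X$ alone, and the analogous one holds for $\X'$.

\section{Rigidity}\label{sec:rigidity}

\subsection{Measurable embeddings are maximal}

\begin{teor}\label{core}
Assume $n\geq3$ and $\dim\X'\leq n$, and let $\Omega$ be a measurable embedding of $\Gamma$ into $\Lambda$. Then $\dim\X'=n$. Moreover, for every boundary field $\phi$, the natural map $N_\omega$ is an isometry for almost every $\omega$.
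\end{teor}

\begin{proof}
A measurable equivariant labelling of $S=K_0\sqcup L_0$ by elements of $\cP(\X)$, depending on $\omega$, gives a bounded $n$-cocycle over $\Omega$ by composition with $V_\X$. The same holds for $\X'$ when its dimension is $n$.

First label $v\in K_0$ by $\nu_v$ and $v'\in L_0$ by $\nu_{\bar u_\omega(v')}$. By \eqref{visual}, the resulting cocycle takes the value $\Vol(M)>0$ on $[M]$ for every $\omega$. Proposition \ref{proportionality} then gives $\dim\X'=n$. Multiplying this cocycle by the indicator function of $\{\deg=0\}$ and using \eqref{formula}, we see that $\deg\neq0$ almost everywhere.

Formula \eqref{formula} remains valid on invariant subsets of $\Omega$, and reversing the orientation of $\X'$ changes the sign of $\deg$. So we can treat $\{\deg>0\}$ and $\{\deg<0\}$ separately, and assume $\deg>0$.

Let $\overline\Omega$ be the space $\Omega$ with the invariant measure $\deg\cdot m$. Since $Y$ has finite measure in $\overline\Omega$, this is a measurable embedding of $\Lambda$ into $\Gamma$. Choose a boundary field $\bar\phi$ for it, with associated measures $\bar\mu_{\omega,y}\in\cP(\X)$ for $y\in\X'$. Let $\Theta$ and $\Theta'$ be the cocycles given by the following labellings:
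\[
\begin{array}{c|ccc}
 & v\in K_0 & v'\in L_0 & \text{values in}\\ \hline
\Theta & \nu_v & \bar\mu_{\omega,v'} & \cP(\X)\\
\Theta' & \mu_{\omega,v} & \nu_{v'} & \cP(\X')
\end{array}
\]
By \eqref{visual}, $\Theta_\omega[M]=\Vol(M)$ and $\Theta_\omega'[M']=\Vol(M')$. We apply \eqref{formula} to both cocycles, and Proposition \ref{MW} to both embeddings:
\begin{align*}
m(X)\Vol(M)&=\int_Y\deg(\omega)\,\Theta_\omega[M']\,dm=\Vol(\overline\Omega,\bar\phi)\\
&\leq\Vol(M')\int_Y\deg(\omega)\,dm=\int_Y\deg(\omega)\,\Theta'_\omega[M']\,dm\\
&=\int_X\Theta'_\omega[M]\,dm=\Vol(\Omega,\phi)\leq m(X)\Vol(M).
\end{align*}
So the last inequality is an equality, and Proposition \ref{MW} concludes the proof.
\end{proof}

\subsection{Proper cocycles}

\begin{proof}[Proof of Theorem \ref{main}]
Denote the given lattice by $\Gamma_0$, keeping $\Gamma$ and $\Lambda$ for the uniform lattices of Section \ref{sec:l1}. Let $\mathcal D\subset G$ be a fundamental domain for the left action of $\Gamma_0$.

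Suppose that $\sigma$ has the stated form, and identify $\X'$ with $\X$. The map $(x,g)\mapsto(x,f(x)^{-1}g)$ conjugates the skew action to the diagonal action on $X\times G$. The latter has fundamental domain $X\times\mathcal D$, so $\sigma$ is proper by Lemma \ref{proper}.

Conversely, let $\sigma$ be proper. Choose $\phi^\sigma$ as in \eqref{amenable}, and put $\mu_{x,p}=\int\phi^\sigma(x,\xi)\,d\nu_p(\xi)$. We claim that, for almost every $x$, these measures are non-atomic and
\[
f(x)\colon\X\to\X',\qquad p\mapsto\bary(\mu_{x,p}),
\]
is an isometry. The claim is unchanged if we replace $X$ by its product with a free probability measure-preserving action, and pull back $\sigma$ and $\phi^\sigma$. By Lemma \ref{proper}, we may thus assume that the skew action has a fundamental domain $\mathcal E\subset X\times G'$.

Let $\Omega$ be the quotient of $G\times X\times G'$ by the action $\gamma(g,x,g')=(\gamma g,\gamma x,\sigma(\gamma,x)g')$ of $\Gamma_0$. The group $G\times G'$ acts on it, preserving the measure, by
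\[
(a,b)[g,x,g']=[ga^{-1},x,g'b^{-1}].
\]
As a $G'$-space, $\Omega$ is $\mathcal D\times X\times G'$, so $\Lambda$ has a fundamental domain of finite measure. As a $G$-space, it is $G\times\mathcal E$, so $\Gamma$ has a fundamental domain. Thus $\Omega$ is a measurable embedding of $\Gamma$ into $\Lambda$, and $\dim\X'=n$ by Theorem \ref{core}.

The formula $\phi_{[g,x,g']}(\xi)=(g')^{-1}\phi^\sigma(x,g\xi)$ defines a boundary field, whose associated measures are $(g')^{-1}\mu_{x,gp}$. They are non-atomic by Lemma \ref{atoms}, and the natural map is $(g')^{-1}\circ f(x)\circ g$. The claim now follows from Theorem \ref{core}.

The map $f$ is measurable, because $x\mapsto f(x)(p)$ is measurable for each $p$. Finally, $\mu_{\gamma x,\gamma p}=\sigma(\gamma,x)\mu_{x,p}$ gives $f(\gamma x)\gamma=\sigma(\gamma,x)f(x)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:max}]
Conditions (2) and (3) are equivalent by Theorem \ref{main}. In (2), the sign of the conjugating map is $\Gamma$-invariant, because both cocycles take values in $\po^\circ(n,1)$. It is therefore constant by ergodicity, and (1) and (2) are equivalent by \cite[Theorem 1.1]{MS}.

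The skew action of the cocycle $\Gamma\times X\to\Gamma$ of a self-coupling is the action of the first copy of $\Gamma$ on the coupling. This action has a fundamental domain, so the cocycle is proper by Lemma \ref{proper}.
\end{proof}

\subsection{Couplings}

\begin{proof}[Proof of Theorem \ref{taut}]
Exchanging $G$ and $G'$ if necessary, we may assume $\dim\X'\leq\dim\X$. Write $\Omega\cong X_0\times G'$, where $X_0$ is a finite measure-preserving $G$-space and $G$ acts through a cocycle $G\times X_0\to G'$. Apply \eqref{amenable} to this cocycle and extend equivariantly. We obtain a map $\phi$ with $\phi_{(a,b)\omega}(a\xi)=b\phi_\omega(\xi)$ for every $(a,b)\in G\times G'$ and almost every $(\omega,\xi)$.

Under $\Gamma\times\Lambda$, the space $\Omega$ is a measurable embedding and $\phi$ is a boundary field. By Theorem \ref{core}, the natural map takes values in $\Isom(\X,\X')$. It inherits the equivariance $N_{(a,b)\omega}=bN_\omega a^{-1}$ from $\phi$.

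Let $N'$ be another such map. Then $N_\omega^{-1}N'_\omega\in G$ is $G'$-invariant, and its distribution over $X_0$ is a finite conjugation-invariant measure on $G$. Let $a\in G$ be a hyperbolic element. By Poincar\'e recurrence, for almost every $g$ the elements $a^kga^{-k}$ stay bounded along a sequence $k\to+\infty$. Such a $g$ fixes the repelling point of $a$. Using countably many $a$ whose repelling points are dense, we get $g=e$ almost surely. Hence $N=N'$.

When $G=G'$, the map required in the definition of tautness is $\Phi(\omega)=N_\omega^{-1}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ME}]
(1) By \cite[Theorem 2.1]{BFS1}, a unimodular group that is measure equivalent to a taut group $G$ has a continuous homomorphism to $G$ with compact kernel and closed image of finite covolume. For a countable group, the kernel is finite and the image is a lattice. The converse holds because all lattices in $G$, and their extensions with finite kernel, are measure equivalent.

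(2) The space $(\Gamma_1\times\Gamma_2)\backslash(G\times\Omega\times G)$ is a $(G,G)$-coupling. For the action of the $i$-th copy of $G$ it is isomorphic to $G\times Z_i$, where $Z_1$ and $Z_2$ have measures
\[
m(\Gamma_1\backslash\Omega)\covol(\Gamma_2)\qquad\text{and}\qquad m(\Gamma_2\backslash\Omega)\covol(\Gamma_1).
\]
For each $i$, equivariance and unimodularity show that $\Phi$ pushes the measure forward to the Haar measure of $G$ multiplied by the measure of $Z_i$. So the two displayed numbers agree. The last assertion follows because an orbit equivalence of free actions gives a coupling in which the two groups have a common fundamental domain.
\end{proof}

\begin{thebibliography}{BFS2}

\bibitem[AG]{AG} D. J. Allcock and S. M. Gersten, \emph{A homological characterization of hyperbolic groups}, Invent. Math. 135 (1999), 723--742.

\bibitem[BFS1]{BFS1} U. Bader, A. Furman and R. Sauer, \emph{Integrable measure equivalence and rigidity of hyperbolic lattices}, Invent. Math. 194 (2013), 313--379.

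\bibitem[BFS2]{BFS2} U. Bader, A. Furman and R. Sauer, \emph{Efficient subdivision in hyperbolic groups and applications}, Groups Geom. Dyn. 7 (2013), 263--292.

\bibitem[BCG]{BCG} G. Besson, G. Courtois and S. Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. 5 (1995), 731--799.

\bibitem[BC]{BC} J. Boland and C. Connell, \emph{Minimal entropy rigidity for foliations of compact spaces}, Israel J. Math. 128 (2002), 221--246.

\bibitem[Bor]{Bor} A. Borel, \emph{The $L^2$-cohomology of negatively curved Riemannian symmetric spaces}, Ann. Acad. Sci. Fenn. Ser. A I Math. 10 (1985), 95--105.

\bibitem[BBI]{BBI} M. Bucher, M. Burger and A. Iozzi, \emph{A dual interpretation of the Gromov--Thurston proof of Mostow rigidity and volume rigidity for representations of hyperbolic lattices}, Trends in Harmonic Analysis, Springer, 2013, 47--76.

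\bibitem[FH]{FH} D. Fisher and T. Hitchman, \emph{Cocycle superrigidity and harmonic maps with infinite-dimensional targets}, Int. Math. Res. Not. (2006), Art. ID 72405.

\bibitem[Fur]{Fur} A. Furman, \emph{Gromov's measure equivalence and rigidity of higher rank lattices}, Ann. of Math. 150 (1999), 1059--1081.

\bibitem[Gab]{Gab} D. Gaboriau, \emph{Invariants $\ell^2$ de relations d'\'equivalence et de groupes}, Publ. Math. IH\'ES 95 (2002), 93--150.

\bibitem[Gur]{Gur} A. Gurieva, \emph{Self measurable embeddings of mapping class groups}, arXiv:2610.12054.

\bibitem[JM]{JM} D. Johnson and J. J. Millson, \emph{Deformation spaces associated to compact hyperbolic manifolds}, Discrete Groups in Geometry and Analysis, Birkh\"auser, 1987, 48--106.

\bibitem[LS]{LS} J.-F. Lafont and B. Schmidt, \emph{Simplicial volume of closed locally symmetric spaces of non-compact type}, Acta Math. 197 (2006), 129--143.

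\bibitem[Min1]{Min1} I. Mineyev, \emph{Higher dimensional isoperimetric functions in hyperbolic groups}, Math. Z. 233 (2000), 327--345.

\bibitem[Min2]{Min2} I. Mineyev, \emph{Straightening and bounded cohomology of hyperbolic groups}, Geom. Funct. Anal. 11 (2001), 807--839.

\bibitem[MS]{MS} M. Moraschini and A. Savini, \emph{A Matsumoto--Mostow result for Zimmer's cocycles of hyperbolic lattices}, arXiv:1909.00846.

\bibitem[Mos]{Mos} G. D. Mostow, \emph{Strong rigidity of locally symmetric spaces}, Ann. of Math. Studies 78, Princeton University Press, 1973.

\bibitem[PT]{PT} J. Peterson and A. Thom, \emph{Group cocycles and the ring of affiliated operators}, Invent. Math. 185 (2011), 561--592.

\bibitem[Pra]{Pra} G. Prasad, \emph{Strong rigidity of $\mathbb Q$-rank $1$ lattices}, Invent. Math. 21 (1973), 255--286.

\bibitem[Rua]{Rua} Y. Ruan, \emph{The Cayley hyperbolic space and volume entropy rigidity}, arXiv:2203.14418.

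\bibitem[Sav1]{Sav1} A. Savini, \emph{Natural maps for measurable cocycles of compact hyperbolic manifolds}, arXiv:1909.07712.

\bibitem[Sav2]{Sav2} A. Savini, \emph{Integrable tautness of isometries of complex hyperbolic spaces}, arXiv:2003.05237.

\bibitem[Zim1]{Zim1} R. J. Zimmer, \emph{Strong rigidity for ergodic actions of semisimple Lie groups}, Ann. of Math. 112 (1980), 511--529.

\bibitem[Zim2]{Zim2} R. J. Zimmer, \emph{Ergodic theory and semisimple groups}, Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
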